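# Error Scaling Laws for Optimal Estimation from Relative Rotation Measurements in the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the estimation of orientations from noisy measurements of the relative rotation between neighboring nodes of a planar network. For vector-valued variables, the error variance of the best linear estimate is $\sigma^2R$, where $\sigma^2$ is the noise variance and $R$ is the effective resistance to the reference node. We determine the law that replaces this one for rotations on the square lattice, over all estimators, in the limit of small noise and large distance. For $SO(3)$, the optimal error is distributed as Brownian motion on the group at time $-\frac43\log(1-\frac34\sigma^2R)$. This time becomes infinite at distance $\exp((4\pi/3+o(1))/\sigma^2)$. Beyond that distance, information about a node decays exponentially. Up to that distance, an explicit multiscale estimator is asymptotically optimal. The same law holds, with explicit constants, for every compact connected Lie group with simple Lie algebra.

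## I. Introduction

Networks of cameras, robots or sensors often have to agree on a common coordinate frame. A node $x$ does not know its orientation $\theta_x\in SO(3)$, but two neighbors $x$ and $y$ can measure
$$Y_{xy}=\theta_x^{-1}N_{xy}\,\theta_y, \tag{1}$$
where $N_{xy}$ is a random rotation close to the identity. One node $o$ serves as the reference. The task, known as synchronization [2], is to estimate the orientation of a distant node $u$.

Barooah and Hespanha [1] asked how the error grows with distance when the variables are vectors. Using effective resistance, they showed that the variance of the best linear unbiased estimate is linear, logarithmic or bounded in one, two or three dimensions. Their localization model assumes that a compass supplies the common frame. If the frame must itself be estimated, linearizing (1) suggests a variance of $\sigma^2R$ per axis. In the plane $R$ is unbounded, so the linearization must eventually fail, however small the noise is.

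In this paper we find what takes its place. On the square lattice, as $\sigma\to0$ with $\sigma^2R$ held fixed,
$$\min_{\hat\theta_u}\ \mathbb E\|\hat\theta_u-\theta_u\|_F^2\ \longrightarrow\ 6\Big[1-\big(1-\tfrac34\sigma^2R\big)_+^{4/3}\Big], \tag{2}$$
where the minimum is over all $SO(3)$-valued estimators. The value $6$ is the error of a blind guess. A planar network therefore has a sharp *horizon*, at $\sigma^2R=4/3$, past which no algorithm can propagate a frame. We also obtain the whole limiting posterior distribution.

The horizon is caused by noncommutativity. The Fisher information carried by a region acts as an electrical conductance. The corresponding current is a vector in the Lie algebra, so it turns when the region is rotated. As a result, the conductance falls by a fixed amount per unit of logarithmic scale. We bound this loss from below by an exact identity and from above by constructing an estimator, and the two constants agree.

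Cramér–Rao bounds for synchronization were derived in [3], and exact minimax errors are known on well-connected random graphs [4]. Abbe, Massoulié, Montanari, Sly and Srivastava [5] proved that recovery at arbitrary distance is possible on $\mathbb Z^d$, $d\ge3$, at small noise, and is impossible for $SO(2)$ on $\mathbb Z^2$. The posterior is a disordered spin system on the Nishimori line, studied for $d\geq3$ by Garban and Spencer [6]. Nahum and Jacobsen [7] observed that the planar case depends on a renormalization flow, which they left for later work. We know of no earlier derivation of (2).

For ferromagnets without disorder, the loss of stiffness through noncommutativity was predicted by Polyakov [8]. Recent preprints prove the resulting exponential decay for the $O(n)$ models, $n\ge3$ [9], [10], and the exact mass asymptotics for $O(4)$ [11]. Those statements do not cover our posterior, whose loss rate turns out to be three times Polyakov's, and we do not use them.

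Several of our tools have well-known ancestors. Lemma 1 is a Ward identity of the kind used in [12], [13]. Subadditivity over squares is borrowed from homogenization [14]. The estimator is inspired by Balaban's covariant block averages [15]. The erasure argument of Section VI is a block version of the high-noise argument in [5].

*Organization:* Section II states the results. Section III develops the electrical analogy, and Section IV describes the estimator. Section V proves the scaling law. Section VI treats distances beyond the horizon, and Section VII lists open problems. The analysis of one step of the estimator is in the Appendix.

## II. Problem Statement and Main Results

Let $G$ be a compact connected Lie group whose Lie algebra $\mathfrak g$ is simple, of dimension $n$. Fix an invariant inner product on $\mathfrak g$, and let $|g|$ be the distance from $g$ to the identity. For an irreducible unitary representation $\rho$, define $c_\rho$ by $\sum_a\rho(a)^2=-c_\rho I$, where $a$ runs over an orthonormal basis of $\mathfrak g$. Let $c$ be this constant for the adjoint representation, and put
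$$b=\frac{3c}{8\pi}.$$
For $SO(3)$, with $|g|$ the rotation angle, $c=2$.

The law $H_\tau$ of Brownian motion on $G$ at time $\tau$ is characterized by $\int\rho\,dH_\tau=e^{-c_\rho\tau/2}I$. We use repeatedly that jointly Ad-invariant random vectors in $\mathfrak g$ have mean zero and scalar cross-covariance matrices, by Schur's lemma.

### A. Measurement Networks

The node variables $\theta_x$ are independent and Haar distributed. Each edge $e=(x,y)$ of the measurement graph has a *tail* $x$ and a measurement $Y_e$. Given $\theta$, the measurements are independent, with densities $p_e(\cdot\mid\theta_x^{-1}\theta_y)$ that are positive and smooth in the group argument. Define the *current* $\mathsf j_e\in\mathfrak g$ and the Fisher information $\beta_e$ by
$$\langle a,\mathsf j_e\rangle=\frac{d}{ds}\Big|_{s=0}\log p_e(Y_e\mid\theta_x^{-1}e^{-sa}\theta_y),\qquad \beta_e=\frac1n\mathbb E|\mathsf j_e|^2 .$$

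**Assumption 1 (sparse network).** The graph is drawn in $\mathbb R^2$ with finitely many nodes in each bounded set and with edges of length at most $1$. The sum of $\beta_e$ over the edges with tail in any unit square is at most $\beta$.

Squares are axis-parallel and half-open. After rescaling, the assumption holds for every graph that is sparse in $\mathbb R^2$ in the sense of [1], provided the $\beta_e$ are bounded.

**Assumption 2 (lattice network).** The graph is $\mathbb Z^2$, with edges directed rightward and upward, and the measurements are given by (1). The $N_e$ are i.i.d. and independent of $\theta$, with a smooth, positive, conjugation-invariant density. As $\sigma\to0$,
$$\sigma^2\beta_e\to1,\qquad \mathbb E|N_e|^2=(n+o(1))\sigma^2,\qquad \mathbb E|N_e|^m=O(\sigma^m)\ \text{ for every }m.$$

By Laplace's method, this holds for the Langevin density on $SO(3)$, which is proportional to $\exp(\operatorname{tr}N/(2\sigma^2))$.

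### B. Error Scaling Laws

The law of $Y$ is unchanged when all $\theta_x$ are multiplied on the left by the same element. We may therefore take $\theta_o=1$. Define
$$\tau(t)=-\frac1{\pi b}\log(1-bt),\qquad 0<t<1/b .$$

**Theorem 1 (Error Scaling Law).** *Under Assumption 2, let $\sigma\to0$ and let $u$ vary so that $\sigma^2\log|u-o|\to t\in(0,\infty)$.*

1. *If $t<1/b$, there is an estimator $\hat\theta_u$ such that the conditional law of $\hat\theta_u\theta_u^{-1}$, given all measurements, converges weakly in probability to $H_{\tau(t)}$. The law of this error given $\theta$ does not depend on $\theta$.*
2. *If $t\ge1/b$, the conditional law of $\theta_u$, given all measurements, converges weakly in probability to Haar measure.*

Any other estimator has the form $a(Y)\hat\theta_u$. Hence, for every continuous loss $\mathcal L$, the Bayes and minimax risks both converge to $\min_a\int \mathcal L(ag)\,dH_\tau(g)$, where $H_\tau$ is read as Haar measure in case 2. On $\mathbb Z^2$ one has $R=\pi^{-1}\log|u-o|+O(1)$, so
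$$\tau=-\frac8{3c}\log\Big(1-\frac{3c}8\,\sigma^2R\Big)+o(1).$$
This gives (2).

**Theorem 2 (Beyond the Horizon).** *Under Assumption 1, let $\mathbb P_g$ be the joint law, given $\theta_u=g$, of all measurements and all $\theta_x$ with $|x-u|\ge r$. Then for all $r>0$ and $g,g'\in G$,*
$$\|\mathbb P_g-\mathbb P_{g'}\|_{TV}\le Ce^{-r/\xi},\qquad \xi=e^{C(1+\beta)},$$
*where $C$ depends only on $G$ and its metric. Under Assumption 2 one can take*
$$\xi=\exp\big((1/b+o(1))/\sigma^2\big),$$
*and $1/b$ cannot be replaced by a smaller number.*

**Table I.** Optimal error for $SO(3)$ on the square lattice as $\sigma\to0$.

| Regime | Law of the optimal error |
|---|---|
| $\sigma^2R$ small | nearly Gaussian, with variance $\sigma^2R$ per axis, as in [1] |
| $\sigma^2R<4/3$ | $H_\tau$ with $\tau=-\frac43\log(1-\frac34\sigma^2R)$ |
| $\sigma^2R>4/3$ | within $Ce^{-r/\xi}$ of uniform at distance $r$ |

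## III. Electrical Analogy

### A. Currents and Conductances

In this section all $\theta_x$, including $\theta_o$, are Haar distributed. For a finite edge set $F$, let $V(F)$ be its set of endpoints. Let $F^\circ\subset V(F)$ consist of the *interior* nodes, those whose edges all lie in $F$. Put
$$P_F=\mathbb E[\ \cdot\mid Y,\ \theta_x\text{ for }x\notin F^\circ].$$
This operator integrates over $\theta_{F^\circ}$ against the normalized weight $\prod_{e\in F}p_e$.

A function is *local to $F$* if it depends only on $Y_F$ and $\theta_{V(F)}$. It has *type $\rho$* if $T(Y,g\theta)=\rho(g)T(Y,\theta)$ for all $g\in G$. The operator $P_F$ preserves both properties. Functions local to vertex-disjoint edge sets are independent.

For a real edge function $\omega$, define
$$J_F(\omega)=P_F\sum_{e\in F}\omega_e\mathsf j_e,\qquad \mathcal C_F(\omega)=\frac1n\mathbb E|J_F(\omega)|^2\le\sum_{e\in F}\beta_e\omega_e^2 .$$
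The current $J_F(\omega)$ is local to $F$ and has type Ad. Since $\mathbb E[\mathsf j_e\mid\theta]=0$,
$$\mathbb E[J_F(\omega)\mid Y\text{ off }F,\ \theta\text{ off }F^\circ]=0. \tag{3}$$
Currents of disjoint edge sets are therefore orthogonal. If $F$ is the disjoint union of sets $F_i$, then $J_F=P_F\sum_iJ_{F_i}$, and so
$$\mathcal C_F(\omega)\le\sum_i\mathcal C_{F_i}(\omega). \tag{4}$$

We identify a square $Q$ with the set of edges whose tail lies in it. For $e=(x,y)$ write $\nabla h_e=h(x)-h(y)$ and $\omega^\nu_e=\langle\nu,x-y\rangle$. The *conductivity at scale $\ell$* is
$$\kappa_\ell=\sup\{\ell^{-2}\mathcal C_Q(\omega^\nu):\ Q\text{ has side }\ell,\ |\nu|=1\}.$$
By (4), $\kappa_{L\ell}\le\kappa_\ell$ for every integer $L\ge1$.

### B. Rotating a Region

**Lemma 1 (Ward Identity).** *Let $T\in L^2$ be local to $F_0$ and of nontrivial type $\rho$. Let $h$ be a real node function equal to a constant $h_0$ on $V(F_0)$. Let $F_1,\dots,F_m$ be disjoint edge sets that cover the support of $\nabla h$ and share no vertex with $F_0$. Put $S=\sum_{i\ge1}J_{F_i}(\nabla h)$. If $F$ contains all these sets and $h$ vanishes off $F^\circ$, then*
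$$P_F\big[c_\rho h_0T-\rho(S)T\big]=0. \tag{5}$$
*If $h_0=1$ and $\mathcal C=\sum_{i\ge1}\mathcal C_{F_i}(\nabla h)$, then*
$$\mathbb E|P_FT|^2\le\frac{\mathcal C}{\mathcal C+c_\rho}\,\mathbb E|T|^2. \tag{6}$$

*Proof.* In the integral defining $P_FT$, substitute $\theta_x\to e^{sh(x)a}\theta_x$, which preserves Haar measure. Differentiating at $s=0$ gives
$$P_F\Big[h_0\rho(a)T+\Big\langle a,\sum_e\nabla h_e\,\mathsf j_e\Big\rangle T\Big]=0 .$$
Apply $\rho(a)$ and sum over an orthonormal basis. Since $P_F=P_FP_{F_i}$ and $T$ does not depend on $\theta_{F_i^\circ}$, the sum of currents may be replaced by $S$. This proves (5).

The vector $S$ is centered, is independent of $T$, and has covariance $\mathcal CI$. For $h_0=1$ and any real $\lambda$, the variable $(1-\lambda)T+\lambda c_\rho^{-1}\rho(S)T$ has projection $P_FT$. Its second moment is $((1-\lambda)^2+\lambda^2\mathcal C/c_\rho)\mathbb E|T|^2$. Minimizing over $\lambda$ gives (6). ∎

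### C. Loss of Conductivity

The key step is to apply Lemma 1 to the currents themselves.

**Lemma 2.** *Under Assumption 2, let $0<\delta<1$. For every sufficiently large integer $L$, and then all sufficiently small $\sigma$, the following holds. For every integer $\ell\ge1$ and every $B\ge\delta\sigma^{-2}$,*
$$\kappa_\ell\le B\quad\Longrightarrow\quad\kappa_{L\ell}\le B-(1-\delta)\,b\log L .$$

*Proof.* In this proof $o(1)$ is small when $L$ is large and then $\sigma$ is small. Fix a unit vector $\nu$, and put $M=L/\log L$ and $\hat z=z/|z|$. Take an even smooth vector field $K$ on $\mathbb R^2$ that equals $\nu$ for $|z|\le10$, vanishes for $|z|\ge M$, and satisfies
$$K(z)=\frac{\nu\log(M/|z|)+\frac13\hat z\langle\hat z,\nu\rangle}{\log M},\qquad 20\le|z|\le M/2 .$$
Radial cutoffs give $|D^iK|\le C|z|^{-i}/\log M$ for $i=1,2$. If $\alpha$ is the angle between $z$ and $\nu$, then on this annulus
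$$\tfrac12|DK+DK^T|^2=\frac{20\cos^2\alpha+4\sin^2\alpha}{9|z|^2\log^2M}.$$
Consequently
$$\mathcal E:=\sum_{z\in\mathbb Z^2}\tfrac12|DK+DK^T|^2(z)=\frac{8\pi/3+o(1)}{\log M}.$$

Divide a square $Q$ of side $L\ell$ into squares $Q_z$ of side $\ell$, indexed by lattice points $z$. Put $J_z^i=\ell^{-1}J_{Q_z}(\omega^{e_i})$ for $i=1,2$. Under Assumption 2 these currents are functions of the noise in $Q_z$ alone, so they are independent for different $z$. The covariance of $(J_z^1,J_z^2)$ is at most $BI$.

Call $z$ *inner* if $Q_z$ is at distance more than $2M\ell$ from the boundary of $Q$. A fraction $1-o(1)$ of the squares are inner. For inner $z$, apply (5) with $T=J_z^i$ and $h(x)=K_i((x-\text{center of }Q_z)/\ell)$. This gives
$$P_Q\big(c\,\nu_iJ_z^i-[S_z^i,J_z^i]\big)=0,\qquad S_z^i=\sum_{z'\ne z}\Big(\sum_{i'}\partial_{i'}K_i(z'-z)J_{z'}^{i'}+R^i_{z,z'}\Big).$$
The remainder $R^i_{z,z'}$ is a current of $Q_{z'}$. Taylor's formula gives
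$$\mathbb E|R^i_{z,z'}|^2\le C\sigma^{-2}|z'-z|^{-4}/\log^2M.$$

Let $W=\sum_{z\text{ inner}}\sum_i[S_z^i,J_z^i]$. Terms belonging to different unordered pairs $\{z,z'\}$ are orthogonal. If both squares are inner, the coefficient of $[J_{z'}^{i'},J_z^i]$ is $(\partial_{i'}K_i+\partial_iK_{i'})(z'-z)$, because $DK$ is odd. We also have $\sum_{a,a'}|[a,a']|^2=nc$, summed over an orthonormal basis. These terms therefore contribute at most $ncB^2L^2\mathcal E$ to $\mathbb E|W|^2$.

The pairs with only one inner square, and the remainders, have second moment $o(B^2L^2\mathcal E)$. Here we use $\sigma^{-2}\le B/\delta$. Hence
$$\mathbb E|W|^2\le(1+o(1))\,ncB^2L^2\mathcal E .$$

For any $\lambda$, the current $\ell^{-1}J_Q(\omega^\nu)$ is the projection of
$$\sum_{z,i}\nu_iJ_z^i-\lambda\sum_{z\text{ inner},\,i}\nu_iJ_z^i+\frac\lambda cW .$$
By independence, $W$ is orthogonal to the linear terms. Thus
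$$(L\ell)^{-2}\mathcal C_Q(\omega^\nu)\le B-(1-o(1))(2\lambda-\lambda^2)B+(1+o(1))\lambda^2B^2\mathcal E/c .$$
Choose $\lambda=c/(\mathcal EB)$, which tends to zero with $\sigma$. The right side becomes $B-(1-o(1))c/\mathcal E$, and $c/\mathcal E=(1+o(1))\,b\log L$. ∎

Since $\kappa_1=\beta_e$, iteration gives
$$\kappa_{L^k}\le \bar B_k:=\max\{\beta_e-(1-\delta)\,bk\log L,\ \delta\sigma^{-2}\}. \tag{7}$$

## IV. A Multiscale Estimator

The estimator repeatedly replaces the problem by one of the same form (1) on a lattice that is $M$ times coarser. Each step repairs isolated outliers and then averages the measurements in a well-chosen local frame. One step raises the effective noise variance from $s$ to about $s+bs^2\log M$. Its reciprocal thus falls by $b\log M$, as in Lemma 2.

In what follows $\eta=\sigma^{9/10}$, and ranges of dependence are measured in the sup norm. We write $\log g$ for the principal logarithm when $g$ lies in a fixed small ball about the identity, and set $\log g=0$ otherwise. Constants written $C$ or $O(\cdot)$ do not depend on $M$, $\sigma$ or the level. Those in $O_M(\cdot)$ may depend on $M$.

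**Proposition 1.** *Under Assumption 2, fix $t<1/b$. Let $M$ be sufficiently large, and then $\sigma$ sufficiently small. For $0\le j\le t/(\sigma^2\log M)$ there are triples $(\theta^j,Y^j,N^j)$ on $M^j\mathbb Z^2$ that satisfy (1), starting with the given triple. Each $Y^j$ is a function of $Y$, each $N^j$ is a function of $N$, and $\mathbb P(|N^j_e|>\eta)\le\sigma^{10}$.*

*Let $x\in M^j\mathbb Z^2$, and let $X$ be the lower left corner of its cell in $M^{j+1}\mathbb Z^2$. Then $(\theta_X^{j+1})^{-1}\Gamma\,\theta^j_x$ is a function of $Y$, for a random element $\Gamma$ with the following properties.*

1. *$\Gamma$ is a conjugation-equivariant function of the original noise within distance $15M^{j+1}$ of $X$.*
2. *Outside an event of probability $O_M(\sigma^{10})$, we have $|\Gamma|=O_M(\eta)$ and $\log\Gamma=\sum_e\gamma_e\varepsilon_e+O_M(\eta^2)$. The sum has $O_M(1)$ terms, indexed by edges of level $j$, and its coefficients are deterministic with $|\gamma_e|\le C$. Each $\varepsilon_e$ is bounded and centered, satisfies $\mathbb E|\varepsilon_e|^2\le C\sigma^2$, and depends only on the original noise within $CM^j$ of $e$.*
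3. *With $s_j=\sigma^2/(1-b\sigma^2j\log M)$,*
$$\frac1n\mathbb E|\log\Gamma|^2=\frac{s_j\log M}{2\pi}+O\big(\sigma^2\sqrt{\log M}\big).$$

The construction and the proof are in the Appendix.

## V. Proof of Theorem 1

Put $r=|u-o|$, and fix a nontrivial irreducible $\rho$ of dimension $d_\rho$. Set $\tau(t)=\infty$ for $t\ge1/b$.

**[Lower bound on the error:]** We show that
$$\limsup_{\sigma\to0}\ \mathbb E\big\|\mathbb E[\rho(\theta_u)\mid Y,\theta_o]\big\|_F^2\le d_\rho\,e^{-c_\rho\tau(t)}. \tag{8}$$
By martingale convergence, it suffices to work in an arbitrarily large finite box.

Fix $\delta$ and $L$ as in Lemma 2. For each $k\ge0$ with $L^{k+2}\le r/3$, consider the annulus about $u$ with radii $2L^{k+1}$ and $L^{k+2}/2$. Let $h$ equal $1$ inside it and $0$ outside it. In between, let $h$ be affine in $\log|x-u|$, smoothed near the two ends. We can arrange that
$$\int|Dh|^2=\frac{2\pi+o_L(1)}{\log L},\qquad |D^ih|\le \frac{C}{|x-u|^i\log L}\quad(i=1,2),$$
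where $o_L(1)\to0$ as $L\to\infty$.

Cover the support of $\nabla h$ by squares of side $L^k$. On each square, replace $h$ by its affine approximation. The remainders have total conductance $O(\sigma^{-2}L^{-2})$. Since $\mathcal C_F^{1/2}$ is a seminorm, (7) shows that the conductance in (6) satisfies
$$\mathcal C\le(2\pi+o_L(1))\,\bar B_k/\log L .$$

Start with $T=\rho(\theta_u)$ and apply (6) for increasing $k$. At step $k$, take $F$ to be the edges with tail within $L^{k+2}$ of $u$, and then replace $T$ by $P_FT$. The new $T$ has type $\rho$ and is local to $F$, which shares no vertex with the squares of the next annulus.

Continue through the corresponding annuli about $o$, for decreasing $k$. Now use the profile $1-h$, and take $F$ to be the edges with tail at distance at least $L^{k+1}$ from $o$. The node $o$ is never interior. The expectation in (8) is therefore at most
$$d_\rho\prod_k\Big(1+\frac{c_\rho\log L}{(2\pi+o_L(1))\bar B_k}\Big)^{-2}.$$
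As $\sigma\to0$, this tends to
$$d_\rho\exp\Big(-\frac{c_\rho}{\pi+o_L(1)}\int_0^t\frac{ds}{\max\{1-(1-\delta)bs,\ \delta\}}\Big).$$
Letting $L\to\infty$ and then $\delta\to0$ proves (8). By the Peter–Weyl theorem, this proves part 2.

**[Upper bound on the error:]** Let $t<1/b$. Apply Proposition 1 with a slightly larger $t$, up to level $j_*=\lfloor\log_Mr\rfloor-1$. Shift all the grids by one vector, chosen uniformly from $\{0,\dots,M^{j_*}-1\}^2$. Expectations below are conditional on the shift, and "on average" refers to the shift.

Let $u_j$ be the corner of the level-$j$ cell containing $u$, and let $\Gamma_j$ be the element that the proposition attaches to $u_j$. Multiplying over the levels, we can compute $(\theta^{j_*}_{u_{j_*}})^{-1}\Gamma^u\theta_u$, where $\Gamma^u=\Gamma_{j_*-1}\cdots\Gamma_0$. Do the same for $o$, and join $o_{j_*}$ to $u_{j_*}$ by $O_M(1)$ measurements of the top level. This gives an estimator with error
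$$\Delta=\hat\theta_u\theta_u^{-1}=(\Gamma^o)^{-1}\Gamma^*\Gamma^u,$$
where $\Gamma^*\to1$ in probability. The error is a function of the noise alone. By property 1, $\Gamma^o$ and $\Gamma^u$ are independent.

Let $\mathcal F_i$ be generated by the noise within $20M^{i+1}$ of $u$. Suppose that $A$ is a function of the noise whose definition involves $u$ only through its level-$k$ cell, and that $\|A\|_2\le\alpha$. Then, on average,
$$\big\|\mathbb E[A\mid\mathcal F_i]-\mathbb EA\big\|_2\le CM^{i+1-k}\alpha. \tag{9}$$
To see this, fix the grids and let $u$ be uniform in its cell. A nonconstant term of the Hoeffding decomposition of $A$ survives the conditioning only if all its edges are within $20M^{i+1}$ of $u$. This has probability at most $CM^{2(i+1-k)}$.

Put $\lambda_j=\log\Gamma_j$ and $Z_j=\rho(\Gamma_j\cdots\Gamma_0)$, with $\lambda_j=0$ and $Z_j=I$ for $j<0$. Let $m=\lceil\log^2\sigma\rceil$. Outside an event of probability $O_M(m\sigma^{10})$,
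$$Z_j-Z_{j-1}=\rho(\lambda_j)Z_{j-m-1}+D_jZ_{j-2m}+O_M(m^2\eta^3),$$
$$D_j=\tfrac12\rho(\lambda_j)^2+\sum_{i=j-m}^{j-1}\rho(\lambda_j)\rho(\lambda_i).$$
Note that $m^2\eta^3=o(\sigma^2)$. By (9), the expectations of the two products factorize, with average error $o(\sigma^2)$. Conjugation invariance gives $\mathbb E\lambda_j=0$ and $\mathbb E\rho(\lambda_j)^2=-c_\rho n^{-1}\mathbb E|\lambda_j|^2I$.

For the terms with $i<j$, expand $\lambda_j$ by property 2. Only a bounded number of the $\varepsilon_e$ depend on the noise generating $\mathcal F_i$. Apply (9) to these, and use $\|\lambda_i\|_2\le C\sigma\sqrt{\log M}$. On average,
$$\|\mathbb E\rho(\lambda_j)\rho(\lambda_i)\|\le CM^{i+1-j}\sigma^2\sqrt{\log M}+O_M(\eta^3).$$
Also $\mathbb EZ_{j-2m}=\mathbb EZ_{j-1}+O_M(m\eta)$. With property 3, we obtain on average
$$\mathbb EZ_j=\Big(1-\frac{c_\rho s_j\log M}{4\pi}\Big)\mathbb EZ_{j-1}+O\big(\sigma^2\sqrt{\log M}\big).$$

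There are $O(1/(\sigma^2\log M))$ levels, and $\sum_js_j\log M\to\pi\tau(t)$. Hence, on average,
$$\mathbb E\rho(\Gamma^u)=e^{-c_\rho\tau/4}I+O((\log M)^{-1/2})+o(1).$$
The same holds for $\Gamma^o$. Letting $M\to\infty$ slowly enough gives, for every $\rho$,
$$\mathbb E\rho(\Delta)\to e^{-c_\rho\tau/2}I. \tag{10}$$
There are only countably many $\rho$, so the shift can be fixed for each $\sigma$ in such a way that (10) still holds.

**[Conclusion:]** We have $\mathbb E[\rho(\Delta)\mid Y]=\rho(\hat\theta_u)\,\mathbb E[\rho(\theta_u)\mid Y]^*$. By (8) and (10), the second moment of this matrix is asymptotically no larger than the squared norm of its mean. It therefore converges in $L^2$ to $e^{-c_\rho\tau/2}I$. The Peter–Weyl theorem gives part 1. ∎

## VI. Sparse Graphs and the Proof of Theorem 2

We now work under Assumption 1. Call a positive sequence $B_0,\dots,B_k$ *admissible* if $B_0\ge\beta$, $B_{i+1}\ge B_i/2$ and $\kappa_{7^i}\le B_i$.

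**Lemma 3.** *Let $B_0,\dots,B_k$ be admissible, and let $Q$ have side $\ell=7^k$. If $|D^ih|\le\ell^{-i}$ for $i=1,2$ within distance $1$ of $Q$, then $\mathcal C_Q(\nabla h)\le CB_k$.*

*Proof.* On each subsquare of side $7^i$, let $\omega_i$ equal $\omega^\nu$, where $\nu$ is the gradient of $h$ at the center. Write
$$\nabla h=\omega_k+\sum_{i<k}(\omega_i-\omega_{i+1})+(\nabla h-\omega_0).$$
By (4), these terms have conductances at most $B_k$, $C49^{i-k}B_i$ and $C49^{-k}\beta$, respectively. Sum their square roots, using $B_i\le2^{k-i}B_k$. ∎

**Lemma 4.** *If $k\ge1$, an admissible sequence remains admissible when it is extended by*
$$B_{k+1}=B_k\Big(1-\frac1{49(1+CB_k)}\Big).$$

*Proof.* Divide a square $Q$ of side $7\ell$, where $\ell=7^k$, into $49$ squares. Let $W$ be the sum of their currents for $\omega^\nu$, and let $T$ be the central current. Take a smooth $h$ that equals $1$ on the concentric square of side $4\ell$ and $0$ off the concentric square of side $6\ell$.

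Apply Lemma 1 with the $40$ outer squares. Then $Z=T-c^{-1}[S,T]$ satisfies $P_QZ=0$. Lemma 3 gives $\mathbb E|Z|^2\le(1+CB_k)\mathbb E|T|^2$, and (3) gives $\mathbb E\langle W,Z\rangle=\mathbb E|T|^2$. Hence
$$\mathbb E|P_QW|^2\le\mathbb E|W|^2-\frac{\mathbb E|T|^2}{1+CB_k}\le n\ell^2B_k\Big(49-\frac1{1+CB_k}\Big).\qquad∎$$

*Proof of Theorem 2.* Let $\delta_0$ be a small constant, chosen below. Starting from $B_0=B_1=\beta$, Lemma 4 reaches $B_k\le\delta_0$ with $1\le k\le C(1+\beta)$.

Under Assumption 2 we can do better. Use (7), with $L$ a power of $7$. Keep $B_i=\beta=2\beta_e$ until $\kappa_{7^i}\le\delta\sigma^{-2}$, lower $B_i$ to that value by factors of at most $2$, and then use Lemma 4. This reaches $B_k\le\delta_0$ with $\log7^k\le(1/b+C\delta+o(1))\sigma^{-2}$, where $\delta$ is arbitrary. In both cases it suffices to prove the bound with $\xi=\ell:=7^k$.

*Reduction.* Every element of $G$ lies in a maximal torus. It is therefore a product of boundedly many elements $\iota(q)$, where $\iota:SU(2)\to G$ is conjugate to a root homomorphism. Every unit quaternion is a product of two pure unit quaternions. By the triangle inequality, it suffices to compare $\mathbb P_g$ with $\mathbb P_{\iota(q)g}$ when $q^2=-1$.

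*Labels.* Tile the plane with squares of side $\ell$, with $u$ at a corner. Give each corner $v$ a label $z_v\in H=\{\pm1,\pm q\}$. We extend the labels to a smooth map $g^z:\mathbb R^2\to SU(2)$. For each element of $H$, fix a smooth path to it from $1$ that is constant on its first and last thirds. In the strip of half-width $\ell/5$ about a side $(v,w)$, use $z_v$ times the path to $z_v^{-1}z_w$, parametrized along the side.

Since $SU(2)$ is simply connected, this map extends smoothly into each square. Choose the extensions so that $g^{az}=ag^z$ for $a\in H$. Within distance $1$ of a square, $g^z$ then depends only on the four labels of that square. Its derivatives of order $i$ are $O(\ell^{-i})$.

Write $\theta_x=\iota(g^z(x))\theta'_x$. Here $\theta_u'=g$, the other $\theta'_x$ are Haar, the labels other than $z_u$ are uniform, and all these are independent. The choices $z_u=1$ and $z_u=q$ produce the two laws to be compared.

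Condition on $\theta'$ at all nodes that are at distance at least $r$ from $u$ or are interior to no square. Given $z$, the measurements in different squares are then independent. Their law $\Lambda_Q^z$ in a square $Q$ depends only on its four labels. It is unchanged when these are multiplied by a common element. Let $1-\pi_Q$ be the mass of $\min_z\Lambda_Q^z$.

*Most squares carry no information.* Suppose that $V(Q)$ contains neither $u$ nor a node at distance at least $r$ from $u$. Contracting $Q$ to its center deforms $\iota(g^z)$ to a constant through maps $g_s$, $0\le s\le1$. The logarithmic derivative of the corresponding law is
$$\sum_a\big\langle a,\ J_Q\big(\nabla\langle a,\dot g_sg_s^{-1}\rangle\big)\big\rangle,$$
evaluated at $g_s\theta'$, which is Haar distributed. By Lemma 3, each $\Lambda_Q^z$ is within expected total variation $C\sqrt{\delta_0}$ of one fixed law. Hence $\mathbb E\pi_Q\le C\sqrt{\delta_0}$.

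Declare $Q$ *open* with probability $\pi_Q$. In a closed square, sample the measurements from the normalized common part of the laws, which does not depend on $z$. In an open square, sample them from the normalized remainder. The set of open squares is independent of $z$, and the states of mutually non-touching squares are independent.

*Percolation.* Join corners that belong to a common open square. Suppose that the cluster of $u$ stays within distance $r-3\ell$ of $u$. Multiplying its labels by $q$ turns $z_u=1$ into $z_u=q$. It changes neither the law of the measurements nor the distant node variables.

The total variation distance is thus at most the probability that the cluster reaches farther. There are at most $4\cdot8^m$ self-avoiding chains of $m$ touching squares starting at $u$. Each contains at least $m/9$ mutually non-touching squares. For small $\delta_0$, the probability is therefore at most $Ce^{-r/\ell}$.

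Finally, a constant smaller than $1/b$ would make the posterior asymptotically uniform for some $t<1/b$, contradicting Theorem 1. ∎

## VII. Summary and Future Work

For rotations on the square lattice, the optimal error is still a function of effective resistance, but the function is nonlinear and reaches complete ignorance at a finite resistance. The linear law of [1] is its first-order approximation. With accurate sensors the horizon is extremely distant, so Theorem 1 also shows over how wide a range the linear law can be trusted.

We proved the exact law only for the square lattice with isotropic, nearly Gaussian noise. For general sparse graphs and channels, Theorem 2 gives only an upper bound on the horizon. It would be useful to extend the exact law to random geometric graphs and to anisotropic noise, and to find the lower-order terms of $\log\xi$. We also do not know whether maximum likelihood is optimal all the way to the horizon.

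## References

[1] P. Barooah and J. P. Hespanha, "Error scaling laws for linear optimal estimation from relative measurements," arXiv:0904.2863, 2009.

[2] A. Singer, "Angular synchronization by eigenvectors and semidefinite programming," *Appl. Comput. Harmon. Anal.*, vol. 30, 2011.

[3] N. Boumal, A. Singer, P.-A. Absil and V. D. Blondel, "Cramér–Rao bounds for synchronization of rotations," *Inf. Inference*, vol. 3, 2014.

[4] C. Gao and A. Y. Zhang, "Optimal orthogonal group synchronization and rotation group synchronization," arXiv:2109.13491, 2021.

[5] E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava, "Group synchronization on grids," *Math. Stat. Learn.*, vol. 1, 2018.

[6] C. Garban and T. Spencer, "Continuous symmetry breaking along the Nishimori line," arXiv:2109.01617, 2021.

[7] A. Nahum and J. L. Jacobsen, "Bayesian critical points in classical lattice models," arXiv:2504.01264, 2025.

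[8] A. M. Polyakov, "Interaction of Goldstone particles in two dimensions," *Phys. Lett. B*, vol. 59, 1975.

[9] OpenAI, "Exponential decay in two-dimensional classical O(n) models," preprint, Sept. 2026.

[10] J. Ding, F. Huang and P. Yang, "Exponential decay for the two-dimensional Heisenberg model," arXiv:2611.04908, 2026.

[11] OpenAI, "Exact mass asymptotics for the two-dimensional O(4) lattice model," preprint, Oct. 2026.

[12] N. D. Mermin, "Absence of ordering in certain classical systems," *J. Math. Phys.*, vol. 8, 1967.

[13] M. Aizenman and B. Simon, "Local Ward identities and the decay of correlations in ferromagnets," *Commun. Math. Phys.*, vol. 77, 1980.

[14] S. Armstrong, T. Kuusi and J.-C. Mourrat, *Quantitative Stochastic Homogenization and Large-Scale Regularity*. Springer, 2019.

[15] T. Balaban, "Averaging operations for lattice gauge theories," *Commun. Math. Phys.*, vol. 98, 1985.

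[16] G. F. Lawler and V. Limic, *Random Walk: A Modern Introduction*. Cambridge Univ. Press, 2010.

## Appendix: Proof of Proposition 1

For $g:\mathbb Z^2\to G$, define the gauge transform $N^g_{xy}=g_xN_{xy}g_y^{-1}$. Replacing $(\theta,N)$ by $(g\theta,N^g)$ leaves $Y$ unchanged. Such a replacement is part of the analysis only, so $g$ may depend on the unobserved noise.

Write $\varepsilon=\log N$ and $\bar a_{xy}=(a_x+a_y)/2$. The Baker–Campbell–Hausdorff formula gives
$$\log N^{\exp a}=\varepsilon+\nabla a+[\bar a,\varepsilon+\tfrac12\nabla a]+\text{terms of degree}\ge3, \tag{11}$$
$$\delta_a\varepsilon:=\frac d{ds}\Big|_0\log N^{\exp(sa)}=\nabla a+[\bar a,\varepsilon]+\tfrac1{12}[\varepsilon,[\varepsilon,\nabla a]]+O(|\varepsilon|^3). \tag{12}$$

### A. The Induction

A *noise field* is a stationary random field $(N_e)$ whose law is invariant under simultaneous conjugation and which is $30$-dependent. Edges are located at their tails. For centered, jointly stationary fields of finite range, put
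$$\langle\!\langle A,A'\rangle\!\rangle=\frac1n\sum_x\mathbb E\langle A_0,A'_x\rangle .$$
This form is positive semidefinite. Let $\varepsilon^i$ be the field on edges of direction $i$, and let $\mathbf v$ be the $2\times2$ matrix with entries $\langle\!\langle\varepsilon^i,\varepsilon^{i'}\rangle\!\rangle$. Let $\chi_3$ and $\chi_4$ be the largest absolute joint cumulants, of orders $3$ and $4$, of the coordinates of $\varepsilon$.

The induction hypothesis is
$$\mathbb P(|N_e|>\eta)\le\sigma^{10},\qquad\mathbb E|\varepsilon_e|^2\le A_1\sigma^2,\qquad\|\mathbf v\|\le A_0\sigma^2. \tag{13}$$
Here $A_0=2/(1-bt)$, and $A_1$ is chosen in part E, before $M$.

From such a field we construct a noise field $N'$ on $M\mathbb Z^2$, identified with $\mathbb Z^2$, that satisfies the first two bounds in (13). We show that, for any $0\le s\le A_0\sigma^2$,
$$\mathbf v'=\mathbf v+bs^2(\log M)I+O\big(\sigma^2\|\mathbf v-sI\|\log M+\sigma^4\sqrt{\log M}+\chi_3\big)+O_M(\chi_4+\eta^5), \tag{14}$$
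$$\chi_3'\le\tfrac12\chi_3+C\sigma^4\sqrt{\log M}+O_M(\chi_4+\eta^5),\qquad\chi_4'\le\tfrac12\chi_4+O_M(\eta^5). \tag{15}$$

These estimates close the induction. Initially (13) holds, with $\mathbf v=(1+o(1))\sigma^2I$, $\chi_3=O(\sigma^3)$ and $\chi_4=O(\sigma^4)$. There are at most $t/(\sigma^2\log M)$ steps, and $\eta^5=\sigma^{9/2}$. By (15), the error terms in (14), other than the first, sum to $O(\sigma^2/\sqrt{\log M})$. Moreover, $s_{j+1}=s_j+bs_j^2\log M+O_M(\sigma^6)$. The discrete Gronwall inequality gives
$$\|\mathbf v_j-s_jI\|\le C\sigma^2/\sqrt{\log M}. \tag{16}$$
For large $M$, this maintains the third bound in (13).

### B. Repairing Outliers

Call an edge *bad* if $|N_e|>\eta$. Call a unit face *marked* if the product of $Y$ around it is at distance more than $4\eta$ from the identity. Marks are observable and gauge invariant, and every marked face has a bad edge.

A *defect* is a nonempty set of marked faces of diameter at most $32$, with no other marked face within distance $300$. For each defect, take the closed square of radius $40$ about the lower left corner of its lexicographically first face. Fix a spanning tree of this square that contains all boundary edges but one. Replace the measurement on each interior edge outside the tree by the product along the tree.

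This operation commutes with gauge transforms, so (1) persists when it is also applied to $N$. Afterwards all faces of the square but one have trivial product. The remaining product is conjugate to the product around the boundary.

A *cluster* is a nonempty set of bad edges of diameter at most $30$, with no other bad edge within distance $1000$. Its marked faces, if there are any, form a defect whose square has good boundary edges. Consider the square of radius $100$ about the tail of the cluster's first edge. After the repair, its boundary edges are good and all its face products are $O(\eta)$.

Apply the gauge transform at the interior nodes of this square that trivializes the horizontal edges ending at those nodes. Working from left to right, every vertical edge is then $O(\eta)$. Working from bottom to top, so is every remaining horizontal edge.

The resulting field is stationary, conjugation invariant and $C$-dependent. A given edge or node is affected with probability $O(\sigma^{10})$, so moments and cumulants change by $O(\sigma^{10})$. An edge can now exceed $C\eta$ only if, within distance $2000$ of it, there were two bad edges more than $30$ apart. From now on $N$ denotes the repaired field. It satisfies
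$$\mathbb P(|N_e|>C\eta)\le C\sigma^{20}. \tag{17}$$

### C. Averaging

The Laplacian $\nabla^*\nabla$ on $\mathbb Z^2$ has a fundamental solution equal to $-\frac1{2\pi}\log(|z|/M)+O(|z|^{-2})$ [16, Sec. 4.4]. Multiply it by a smooth radial cutoff that equals $1$ for $|z|\le M/2$ and $0$ for $|z|\ge M$. Call the product $\mathsf k$, and put $\mu=\delta_0-\nabla^*\nabla\mathsf k$. The product rule and harmonicity give
$$\sum\mu=1,\qquad|\mu|\le CM^{-2},\qquad|\nabla\mu|\le CM^{-3},\qquad|\nabla\mathsf k(z)|\le \frac C{1+|z|}.$$
Define
$$\varphi(\varepsilon)=-\mathsf k*\nabla^*\varepsilon,\qquad\Pi\varepsilon=\varepsilon+\nabla\varphi(\varepsilon).$$
Then $\varphi(\nabla a)=\mu*a-a$ and $\varphi(\Pi\varepsilon)=\varphi(\mu*\varepsilon)$. At frequency $p\in[-\pi,\pi]^2$, the symbol of $\Pi$ is bounded, and
$$|\hat\mu|\le C\min\{1,(M|p|)^{-1}\},\qquad|\hat\varphi|\le C\min\{M,|p|^{-1}\}. \tag{18}$$

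Fix $X\in M\mathbb Z^2$ and work in the square of radius $10M$ about it. An *L-path* runs first horizontally and then vertically. For $x$ within $5M$ of $X$, put
$$\psi(\varepsilon)_x=\varphi(\varepsilon)_x-\varphi(\varepsilon)_X+\int_X^x\mu*\varepsilon .$$
The integral denotes the average, over $z\in\{0,\dots,M-1\}^2$, of the signed sum along $X\to X+z\to x+z\to x$. The first two legs are L-paths and the last is a reversed L-path. For the other nodes $x$ of the square, let $\psi(\varepsilon)_x$ be the sum of $\varepsilon$ along the L-path from $X$. In all cases $\psi(\nabla a)_x=a_X-a_x$.

By the implicit function theorem, for $N$ near the identity there is a unique $U=U(N)$ near the identity with $U_X=1$ and $\psi(\log N^U)=0$. It is analytic, and (11) gives
$$\log U_x=\psi(\varepsilon)_x+\psi\big([\overline{\psi(\varepsilon)},\,\varepsilon+\tfrac12\nabla\psi(\varepsilon)]\big)_x+\cdots. \tag{19}$$
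Uniqueness gives, for $h$ near the identity,
$$U_x(N^h)=h_XU_x(N)h_x^{-1}. \tag{20}$$

To extend $U$ to all configurations, let $w_x$ be the product of $N$ along the L-path from $X$ to $x$. Put $U_x(N)=U_x(N^w)w_x$ if $\max_e|N^w_e|$ is below a small threshold depending on $M$. Otherwise put $U_x(N)=w_x$. This agrees with the previous definition near the identity, and it satisfies (20) for all $N$ and $h$.

For $X'=X+Me_i$, the coarse measurement is $Y'_{XX'}=U_{X'}(Y)$. For the analysis, define
$$q=[\overline{\varphi(\varepsilon)},\,\varepsilon+\tfrac12\nabla\varphi(\varepsilon)],\qquad g=\exp(\varphi(\varepsilon)+\varphi(q)),$$
$$\theta'=g\theta,\qquad N'_{XX'}=U_{X'}(N^g).$$
By (20), these satisfy (1). For large $M$, $N'_{XX'}$ depends only on the unrepaired noise within $13M$ of $X$. Hence $N'$ is a noise field.

### D. The Taylor Terms

Let $\Phi_1,\Phi_2,\Phi_3$ be the homogeneous Taylor terms of $\varepsilon'=\log N'_{XX'}$. By (17), outside an event of probability $O_M(\sigma^{20})$,
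$$\Phi_k=O_M(\eta^k),\qquad \varepsilon'=\Phi_1+\Phi_2+\Phi_3+O_M(\eta^4). \tag{21}$$
By (11), $\log N^g=\Pi\varepsilon+\Pi q+\cdots$. With $\zeta=\psi(\Pi\varepsilon)$, formula (19) gives
$$\Phi_1(\varepsilon)=\zeta_{X'},\qquad\Phi_2=\Phi_1(q)+\Psi,\qquad\Psi=\psi\big([\bar\zeta,\Pi\varepsilon+\tfrac12\nabla\zeta]\big)_{X'} .$$
For a linear form in $\varepsilon$, or a quadratic form $\sum W(f,f')[\varepsilon_f,\varepsilon_{f'}]$, write $\|\cdot\|$ for the $\ell^2$ norm of its coefficients.

*The linear term.* The form $\Phi_1$ is a combination, with total absolute weight $O(M)$, of edge values of $\Pi(\mu*\varepsilon)$ and $(\Pi-I)(\mu*\varepsilon)$. We have $\|\mu\|_2\le C/M$ and $\|\nabla\mu\|_2\le C/M^2$. Cauchy–Schwarz with the weight $M^{-2}+|p|^2$ then gives $\int|\hat\mu|\le CM^{-2}\sqrt{\log M}$. For large $M$, therefore,
$$\|\Phi_1\|\le C,\qquad\text{every coefficient of }\Phi_1\text{ has modulus at most }M^{-1/2}. \tag{22}$$

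When $\Phi_1$ is summed over all coarse edges of direction $i$, the $\varphi$ terms and the outer legs telescope. The middle legs cover the edges of direction $i$ uniformly. Thus, coefficient by coefficient,
$$\sum_X\Phi_1^i(\varepsilon)_X=M^{-1}\sum_x\varepsilon_x^i. \tag{23}$$
In particular, the coefficients of $\Phi_1^i$ sum to $M$ over edges of direction $i$, and to $0$ over the others.

*The quadratic term.* If $\alpha_e$ are linear forms, $w_e$ are real numbers and $\mathsf A$ is a Fourier multiplier bounded by $C$, then
$$\Big\|\sum_ew_e[\alpha_e,(\mathsf A\varepsilon)_e]\Big\|^2\le C\sum_ew_e^2\|\alpha_e\|^2. \tag{24}$$
Since $\|\varphi_x\|^2\le C\log M$, this gives $\|\Phi_1(q)\|\le C\sqrt{\log M}$.

We next show that $\|\Psi\|\le C$. Moving $x$ by one step changes $\zeta_x$ by $O(1)$ edge values of the two smoothed fields above, and by $O(M)$ first differences of such values. Hence $\|\nabla\zeta_e\|\le C/M$ within distance $5M$ of $X$. Also $\zeta_X=0$.

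The coefficients of $\psi(\cdot)_{X'}$ are supported within $4M$ of $X$. They split into three parts, bounded by $C/(1+|e-X'|)$, $C/(1+|e-X|)$ and $C/M$. Their $\ell^1$ norm is $O(M)$, so the term $[\bar\zeta,\nabla\zeta]$ contributes $O(1)$. For the term $[\bar\zeta,\Pi\varepsilon]$, inequality (24) bounds the last two parts by $C$. The first part equals
$$[\zeta_{X'},\varphi(\mu*\varepsilon)_{X'}]+\varphi\big([\bar\zeta-\zeta_{X'},\Pi\varepsilon]\big)_{X'} .$$
This is $O(1)$, by $\|\mu*\nabla\mathsf k\|_2\le C$ and (24). We have shown that
$$\|\Psi\|\le C,\qquad\|\Phi_2\|\le C\sqrt{\log M}. \tag{25}$$

The coefficients $W$ of $\Phi_2$ also satisfy, for all edges $f,f'$,
$$\Big|\sum_{z\in\mathbb Z^2}W(f+z,f'+z)\Big|\le CM. \tag{26}$$
For $\Psi$ this is Cauchy–Schwarz, since there are $O(M^2)$ nonzero terms. For $\Phi_1(q)$, the sum is $M$ times the corresponding sum for one $q_e$, by (23). By Parseval's identity, the latter is at most $C\int|\hat\varphi|\le C$.

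*The cubic term.* Let $a_x=x_i\,\mathsf a$, where $\mathsf a\in\mathfrak g$ is a unit vector, so that $\nabla a$ is a constant field. We claim that
$$|\mathbb E\,D\Phi_3(\varepsilon)\nabla a|\le CM\sigma^2. \tag{27}$$
By (20), the variation $\delta_a\varepsilon$ induces a gauge variation $\delta_{a'}\varepsilon'$ on the coarse lattice, with $a'=\mathrm{Ad}(g)a+(\delta_ag)g^{-1}$. Expand $a'=a_0'+a_1'+a_2'+\cdots$ by degree in $\varepsilon$. Since $\varphi(\nabla a)=0$,
$$a'_0=a,\qquad a_1'(X)=\varphi\big([\bar a-a_X,\varepsilon]+[\overline{\varphi(\varepsilon)},\nabla a]\big)_X .$$
The bound on $\nabla\mathsf k$, together with (18), gives $\|a_1'\|\le CM$.

Now compare the terms of degree two in (12):
$$D\Phi_3\nabla a+D\Phi_2[\bar a,\varepsilon]+\tfrac1{12}\Phi_1([\varepsilon,[\varepsilon,\nabla a]])=\nabla a_2'+[\bar a_1',\Phi_1]+[\bar a,\Phi_2]+\tfrac1{12}[\Phi_1,[\Phi_1,\nabla a]].$$
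On the right, differences and averages are taken along the coarse edge. We take expectations term by term.

- We have $\mathbb E\Phi_2=0$, by conjugation invariance.
- We have $\mathbb E\nabla a_2'=0$, by stationarity. Indeed, translating $a$ adds a constant to it, and a constant $a$ gives $a'=a$ exactly.
- The two double brackets and $[\bar a_1',\Phi_1]$ have expectation $O(M\sigma^2)$.
- Finally, $\mathbb E\,D\Phi_2[\bar a,\varepsilon]=\frac cn\sum W(f,f')\,\mathbb E\langle\varepsilon_f,\varepsilon_{f'}\rangle(\bar a_{f'}-\bar a_f)$. The factor multiplying $W$ is translation invariant and has bounded range, so (26) bounds this sum by $CM\sigma^2$.

This proves (27).

### E. Moments of the Coarse Noise

The spectral density of $\varepsilon$ is $\mathbf v+O(A_1\sigma^2|p|)$. The description of $\Phi_1$ preceding (22) gives
$$\mathbb E|\Phi_1|^2\le C(A_0+A_1/M)\sigma^2,$$
with $C$ independent of $A_1$. Choose $A_1$ large, and then $M$ large. By (21), the second bound in (13) is reproduced.

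For the first bound, set $\varepsilon_e$ to zero wherever it exceeds $C\eta$. This keeps it centered, by conjugation invariance. Split each coordinate of $\Phi_1$ into boundedly many sums of independent terms. By (22), the terms are bounded by $d=C\eta M^{-1/2}$, and their total variance is $V\le C\sigma^2$.

Bennett's inequality bounds the probability that such a sum exceeds $x$ by $(eV/(dx))^{x/d}$. With $x$ a small constant multiple of $\eta$, this is $O_M(\sigma^{\sqrt M/C})$. For large $M$, (17) and (21) now give $\mathbb P(|N'_e|>\eta)\le\sigma^{10}$.

The expectation of a homogeneous quartic polynomial in the $O_M(1)$ relevant variables, with coefficients $O_M(1)$, equals its value for the Gaussian field with the same covariance, up to $O_M(\chi_4)$. For that Gaussian field, a quadratic form has variance at most $C\sigma^4\|W\|^2$.

By (22) and finite range, the third and fourth joint cumulants of the $\Phi_1$ are at most $CM^{-1/2}\chi_3$ and $CM^{-1}\chi_4$. By (25) and Hölder's inequality, a moment with one factor $\Phi_2$ and two factors $\Phi_1$ is $O(\sigma^4\sqrt{\log M})+O_M(\chi_4)$. Together with (21), this proves (15).

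It remains to prove (14). By (21), up to $O_M(\eta^5)$, the matrix $\mathbf v'$ is the sum of the following contributions.

*Linear with linear.* By (23), this contribution is exactly $\mathbf v$.

*Linear with quadratic.* By (23), each entry equals
$$\frac1{nM}\sum_{f,f'}W(f,f')\sum_x\mathbb E\langle\varepsilon^i_x,[\varepsilon_f,\varepsilon_{f'}]\rangle .$$
The inner sum is translation invariant, has bounded range, and is $O(\chi_3)$. By (26), the contribution is $O(\chi_3)$.

*Linear with cubic.* Use (23) and Gaussian integration by parts. The result is a bounded number of terms, each equal to $M^{-1}$ times an entry of $\mathbf v$ times a coordinate of the expectation in (27). The contribution is $O(\sigma^4)+O_M(\chi_4)$.

*Quadratic with quadratic.* Pass to the Gaussian field. By (25), the terms involving $\Psi$ are $O(\sigma^4\sqrt{\log M})$. By (23), what remains is $\langle\!\langle q^i,q^{i'}\rangle\!\rangle$. For jointly Gaussian Ad-invariant fields with spectral densities $S$, Wick's formula gives
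$$\langle\!\langle[A,B],[A,B]\rangle\!\rangle=c\int\big(S_{AA}S_{BB}-S_{AB}^2\big)\frac{dp}{(2\pi)^2}.$$

We evaluate this for $\sum_i\nu_iq^i$, where $|\nu|=1$. By (18), frequencies outside $1/M\le|p|\le1$ contribute $O(\sigma^4)$. On that annulus, replace $\bar\varphi$ by $\varphi$, the lattice symbols by their continuum values, $\hat\mu$ by $0$, and the spectral density of $\varepsilon$ by $sI$. The integrand changes by at most
$$C|p|^{-2}\Big(\sigma^4|p|+\frac{\sigma^4}{M|p|}+\sigma^2\|\mathbf v-sI\|\Big).$$

Let $\alpha$ be the angle between $p$ and $\nu$. For $A=\varphi$ and $B=\nu\cdot(\varepsilon+\frac12\nabla\varphi)$, we then have
$$S_{AA}=\frac s{|p|^2},\qquad S_{BB}=s\big(\sin^2\alpha+\tfrac14\cos^2\alpha\big),\qquad S_{AB}^2=-\frac{s^2\cos^2\alpha}{4|p|^2}.$$
The main term is therefore
$$\frac{cs^2\log M}{(2\pi)^2}\int_0^{2\pi}\big(\sin^2\alpha+\tfrac12\cos^2\alpha\big)\,d\alpha=\frac{3c}{8\pi}s^2\log M=bs^2\log M .$$
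It does not depend on $\nu$, so (14) follows by polarization.

### F. Passing Between Levels

Let $x$ lie in the cell of $X$, and let $\theta_x$ denote the node variable before the repair. By (20), the repaired measurements give
$$U_x(Y)=(\theta'_X)^{-1}\Gamma\theta_x,\qquad \Gamma=U_x(N^g)\,g_x\,g_x^{\rm rep},$$
where $g^{\rm rep}$ is the gauge transform of part B. Adding the ranges of the successive levels gives property 1.

Outside an event of probability $O_M(\sigma^{10})$, we have $g_x^{\rm rep}=1$ and
$$\log\Gamma=\zeta_x+\varphi(\varepsilon)_x+O_M(\eta^2).$$
The coefficients of this linear form are bounded, which gives property 2.

Finally, $\|\zeta_x\|\le C$. The frequency integral of part E, applied to $S_{AA}$, gives
$$\frac1n\mathbb E|\varphi(\varepsilon)_x|^2=\frac{s_j\log M}{2\pi}+O\big(\sigma^2+\|\mathbf v_j-s_jI\|\log M\big).$$
Property 3 follows from (16) and Cauchy–Schwarz. ∎
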